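\documentclass[11pt]{article}

\usepackage[a4paper,margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{plain}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\dd}{\mathrm d}

\title{Sharp Sobolev Regularity for Invariant Curves of Twist Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the regularity of essential invariant curves of area-preserving
twist maps of the annulus. By Birkhoff's theorem, such a curve is the graph
of a Lipschitz function $\gamma$. For maps of class $C^r$ with $1<r\le3$, we
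prove that $\gamma'\in W^{s,p}$ whenever $1\le p<\infty$ and
\[
    0<s<\min\Bigl\{\frac{r-1}{r+2},\ \frac{r-1}{p(r+1)}\Bigr\}.
\]
No assumption is made on the rotation number or on the distance of the map
from an integrable one. An explicit construction shows that this threshold is
optimal for every $p$ and every $r$ in this range. We also show that the points
at which the curve is not $C^1$ form a set of Hausdorff dimension at most
$2/(r+1)$. As an application, if the dynamics on the curve is bi-Lipschitz
conjugate to a rotation, then $\gamma\in C^{(r+1)/2}$ for $r<3$, and $\gamma'$
is in the Zygmund class for $r=3$.
\end{abstract}

\section{Introduction}

\subsection{Background}

Essential invariant curves are the barriers to transport for an
area-preserving twist map. Birkhoff~\cite{Birkhoff} proved that each of them
is the graph of a Lipschitz function; see also~\cite[Chapter~I]{Herman1}. The
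separatrix of the pendulum has a corner, so nothing better holds on the
H\"older scale. Numerical studies of critical circles nevertheless find more
regularity than Birkhoff's theorem gives~\cite{OlveraPetrov}. We ask how
much more regular than Lipschitz an \emph{arbitrary} invariant curve must be.

The known general results are qualitative. Using Green bundles,
Arnaud~\cite{Arnaud09} proved that the curve is $C^1$ at every point of a
dense $G_\delta$ set of full Lebesgue measure. She also proved that it is
$C^1$ everywhere if the restricted dynamics is bi-Lipschitz conjugate to a
rotation. For $C^{1+\alpha}$ maps and irrational rotation numbers, Arnaud and
Berger~\cite{ArnaudBerger} showed that the curve is $C^1$ almost everywhere
with respect to the invariant measure. In the opposite direction, and in
answer to a question of Mather, non-differentiable curves with irrational
rotation number were constructed by Arnaud~\cite{Arnaud11,Arnaud14} for $C^1$
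and $C^2$ maps, by Avila and Fayad~\cite{AvilaFayad} for $C^1$ maps with
minimal dynamics, and recently by Wang~\cite{Wang} for smooth maps. To our
knowledge, it was not known whether the derivative of a general invariant
curve has any positive order of Sobolev regularity, even for analytic maps.
We show that it does, and we determine the optimal order for $C^r$ maps with
$1<r\le3$.

The proof has two parts. First, we attach to each interval a number that
measures the deviation of the curve from a parabola over that interval. Along
the iterates of the interval, this number satisfies a Riccati inequality with
additive forcing. A deviation larger than the accumulated forcing would
explode in finitely many forward or backward steps, and the Lipschitz bound
forbids this. Second, a counting argument for circle homeomorphisms shows
that the resulting bound is small for all but a few intervals of a given
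length.

The use of a non-exploding Riccati solution goes back to Hopf~\cite{Hopf} and
Green~\cite{Green}, and it underlies~\cite{Arnaud09}. Those works use the
linearized equation along one orbit, whereas our inequality concerns
intervals of positive length. Its fourth-order cancellation plays the role
that the Schwarzian derivative has in Herman's a priori
estimates~\cite{Herman2}.

\subsection{Main result: Sobolev regularity of invariant curves}

Let $\T=\R/\Z$. A \emph{twist map} is an area-preserving $C^1$
diffeomorphism $F$ of $\T\times\R$, isotopic to the identity, with the
following property: if $(x,y)\mapsto(X,Y)$ is a lift of $F$, then for each
$x$ the map $y\mapsto X(x,y)$ is an increasing diffeomorphism of $\R$. For
non-integer $r$, the class $C^r$ is the local H\"older class.

An \emph{essential invariant curve} is an $F$-invariant simple closed curve
that is not homotopic to a point. By Birkhoff's theorem it is the graph of a
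Lipschitz function $\gamma:\T\to\R$. The restricted dynamics is described by
\[
    g(x):=X(x,\gamma(x)).
\]
This is an increasing bi-Lipschitz homeomorphism of $\R$ with
$g(x+1)=g(x)+1$. We use the same letter for the induced map of $\T$.

For $0<s<1$ and $1\le p<\infty$, the space $W^{s,p}(\T)$ consists of the
functions $f\in L^p(\T)$ for which
\[
    [f]_{s,p}^p:=\int_\T\int_\T\frac{|f(x)-f(x')|^p}{|x-x'|^{1+sp}}
    \,\dd x\,\dd x'<\infty .
\]
Write $\Delta_t^2f(x):=f(x+t)-2f(x)+f(x-t)$, and set
\begin{equation}\label{eq:exponent}
    s(r,p):=\min\Bigl\{\frac{r-1}{r+2},\ \frac{r-1}{p(r+1)}\Bigr\}.
\end{equation}

\begin{theorem}[Sobolev regularity]\label{thm:sobolev}
Let $1<r\le3$, and let the graph of $\gamma$ be an essential invariant curve
of a $C^r$ twist map. For every $1\le p<\infty$ there is $C<\infty$ such that
\begin{equation}\label{eq:besov}
    \|\Delta_t^2\gamma'\|_{L^p(\T)}\le C\,t^{s(r,p)}\log^3(1/t),
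    \quad 0<t\le1/8 .
\end{equation}
In particular, $\gamma'\in W^{s,p}(\T)$ for every $0<s<s(r,p)$.
\end{theorem}

Following~\cite{Arnaud09}, we say that $\gamma$ is \emph{$C^1$ at $x$} if the
quotients $(\gamma(x_1)-\gamma(x_2))/(x_1-x_2)$ converge as $x_1,x_2\to x$
with $x_1\ne x_2$. This implies differentiability at $x$.

\begin{theorem}[Size of the singular set]\label{thm:dimension}
Under the assumptions of Theorem~$\ref{thm:sobolev}$, the set of points at
which $\gamma$ is not $C^1$ has packing dimension, and hence Hausdorff
dimension, at most $2/(r+1)$.
\end{theorem}

\begin{remark}
\begin{itemize}
\item[{\rm(i)}] Both theorems apply with $r=3$ to smoother maps. For example,
every essential invariant curve of the standard map, at any parameter value,
satisfies $\gamma'\in W^{s,5/4}$ for all $s<2/5$. Its singular set has
dimension at most $1/2$.
\item[{\rm(ii)}] The proofs use the generating function only on the strip
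\eqref{eq:strip} below. They therefore apply to invariant curves in the
interior of the phase space of a convex billiard whose boundary is $C^{r+1}$
and has positive curvature.
\end{itemize}
\end{remark}

The assumption $r>1$ cannot be dropped.

\begin{example}[No Sobolev gain for $C^1$ maps]
Let $\gamma\in C^1(\T)$ be arbitrary, and put
\[
    X=x+y-\gamma(x),\quad Y=y-\gamma(x)+\gamma(X).
\]
This is a $C^1$ twist map that fixes every point of the graph of $\gamma$.
The continuous function $\gamma'$ need not belong to any $W^{s,p}$ with
$s>0$.
\end{example}

\subsection{Sharpness of the exponent}

Each of the two terms in \eqref{eq:exponent} corresponds to a different way of
roughening a curve, and one example realizes both.

\begin{theorem}[Optimal examples]\label{thm:example}
For every $r>1$ there is a $C^r$ twist map with an essential invariant curve,
the graph of $\gamma$, such that $\gamma'\notin W^{s,p}(\T)$ whenever
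$1\le p<\infty$ and $s(r,p)<s<1$.
\end{theorem}

Theorems~\ref{thm:sobolev} and~\ref{thm:example} together give the following
answer to our question.

\begin{corollary}[Optimal Sobolev exponent]
Let $1<r\le3$ and $1\le p<\infty$. Consider those $s\in(0,1)$ for which
$\gamma'\in W^{s,p}(\T)$ for every essential invariant curve of every $C^r$
twist map. Their supremum equals $s(r,p)$.
\end{corollary}

\begin{remark}
We do not decide the endpoint $s=s(r,p)$, and we do not prove that the bound
in Theorem~\ref{thm:dimension} is attained. For $r>3$, our results only place
the optimal exponent between $s(3,p)$ and $s(r,p)$. The curve in
Theorem~\ref{thm:example} contains fixed points, so we do not claim
optimality within the class of curves with irrational rotation number.
\end{remark}

\subsection{Application to curves with bounded distortion}

Under the hypothesis of~\cite[Theorem~3]{Arnaud09}, the same estimate gives a
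uniform modulus of continuity for $\gamma'$. No arithmetic condition is
needed.

\begin{theorem}\label{thm:bilip}
Under the assumptions of Theorem~$\ref{thm:sobolev}$, suppose that $g$ is
conjugate to a rotation by a bi-Lipschitz homeomorphism of $\T$. If $r<3$,
then $\gamma\in C^{(r+1)/2}(\T)$. If $r=3$, then $\gamma\in C^1(\T)$ and
$\|\Delta_t^2\gamma'\|_\infty\le Ct$ for $t>0$; in particular,
$\gamma\in C^{2-\varepsilon}(\T)$ for every $0<\varepsilon<1$.
\end{theorem}

Section~\ref{sec:riccati} derives the Riccati inequality and uses it to
approximate $\gamma'$ by affine functions. Section~\ref{sec:counting} counts
the arcs on which this approximation can be poor. The two estimates are
combined in Section~\ref{sec:proofs} to prove Theorems~\ref{thm:sobolev},
\ref{thm:dimension} and~\ref{thm:bilip}. The examples are constructed in
Section~\ref{sec:examples}.

\section{The Riccati Inequality and Affine Approximation}\label{sec:riccati}

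In Sections~\ref{sec:riccati}--\ref{sec:proofs} we work under the assumptions
of Theorem~\ref{thm:sobolev} and put
\[
    k:=r+1\in(2,4].
\]
The positive constants $c$ and $C$ may depend on $F$, $\gamma$ and $r$, and
may change from line to line. An \emph{arc} is a compact interval $I$ with
$0<|I|<1$, or its projection to $\T$.

\subsection{The action along a chord}

The map $(x,y)\mapsto(x,X)$ is a $C^r$ diffeomorphism of $\R^2$, and the form
$Y\dd X-y\,\dd x$ is closed. Hence there is a generating function
$h\in C^k(\R^2)$ with
\[
    y=-\partial_1h(x,X),\quad Y=\partial_2h(x,X),\quad
    \partial_1\partial_2h<0 .
\]
Its derivatives are invariant under $(x,X)\mapsto(x+1,X+1)$. They are
therefore bounded, and $\partial_1\partial_2h\le-c$, on the convex strip
\begin{equation}\label{eq:strip}
    \Sigma:=\bigl\{(x,X):\ \min(g-\mathrm{id})\le X-x\le
    \max(g-\mathrm{id})\bigr\}.
\end{equation}

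Let $S$ be a primitive of $\gamma$ on $\R$. Invariance of the curve means that
\[
    \gamma(x)=-\partial_1h(x,g(x)),\quad \gamma(g(x))=\partial_2h(x,g(x)).
\]
Thus the gradient of $h(x,X)+S(x)-S(X)$ vanishes on the graph of $g$, and the
function takes a constant value $c_0$ there. Set
\[
    H(x,X):=h(x,X)+S(x)-S(X)-c_0 .
\]
The next lemma is a quantitative form of the classical fact that orbits on an
invariant graph minimize the action; compare~\cite{MMS}.

\begin{lemma}[Quadratic excess]\label{lem:excess}
On $\Sigma$ we have $H\ge c\,(\partial_1H)^2$.
\end{lemma}

\begin{proof}
For $(x,X)\in\Sigma$,
\[
    \partial_1H(x,X)=\partial_1h(x,X)-\partial_1h(x,g(x))
    =\mu(x,X)\,\bigl(g(x)-X\bigr),
\]
where $\mu(x,X)\in[c,C]$ is an average of $-\partial_1\partial_2h$ over a
vertical segment in $\Sigma$. Put $x_0=g^{-1}(X)$. The horizontal segment from
$(x_0,X)$ to $(x,X)$ lies in $\Sigma$. Since $g$ is increasing and
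bi-Lipschitz,
\[
    H(x,X)=\int_{x_0}^x\mu(\xi,X)\bigl(g(\xi)-g(x_0)\bigr)\,\dd\xi
    \ge c\,(x-x_0)^2\ge c\,(g(x)-X)^2\ge c\,(\partial_1H(x,X))^2 .
    \qedhere
\]
\end{proof}

Let $f:[0,1]\to\R$ have a Lipschitz derivative that is differentiable at $0$.
Denote by $Rf$ the difference between $f$ and the cubic polynomial with the
same values and first derivatives at $0$ and $1$. Define
\[
    \cL_if:=\int_0^1Rf(t)\,\dd t+i\,(Rf)''(0),\quad i\in\{0,1\}.
\]
These linear functionals vanish on cubic polynomials, and
$|\cL_if|\le C\operatorname{Lip}(f')$.

Let $\mathcal Z$ be the set of $a\in\R$ such that $\gamma$ is differentiable
at $g^n(a)$ for every $n\in\Z$. It is $g$-invariant, and it has full measure
because $g$ is bi-Lipschitz. For an arc $I=[a,b]$ with $a\in\mathcal Z$, put
\[
    S_I(t):=S(a+t|I|),\quad D_i(I):=\cL_iS_I .
\]
Since $\gamma$ is Lipschitz,
\begin{equation}\label{eq:apriori}
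    |D_i(I)|\le C|I|^2 .
\end{equation}

Let $\Pi_I$ be the orthogonal projection of $L^2(I)$ onto the affine
functions. Two integrations by parts show that $(Rf)''$ is orthogonal to the
affine functions on $[0,1]$. Moreover, $f''-(Rf)''$ is affine. Hence
\begin{equation}\label{eq:difference}
    D_1(I)-D_0(I)=|I|^2\bigl(\gamma'(a)-(\Pi_I\gamma')(a)\bigr).
\end{equation}

\begin{lemma}[Riccati inequality]\label{lem:riccati}
For $i\in\{0,1\}$ and every arc $I=[a,b]$ with $a\in\mathcal Z$,
\begin{equation}\label{eq:riccati}
    D_i(gI)\le D_i(I)-c\,\frac{D_i(I)^2}{|I|^2}+C|I|^k .
\end{equation}
\end{lemma}

\begin{proof}
Write $\ell=|I|$, and consider the chord
\[
    \xi(t):=(1-t)\,(a,g(a))+t\,(b,g(b)),\quad 0\le t\le1 .
\]
It lies in $\Sigma$, and $|\xi'|\le C\ell$. Define
\[
    u:=H\circ\xi,\quad v:=(\partial_1H)\circ\xi,\quad
    V(t):=\int_0^tv,\quad
    w:=h\circ\xi,\quad
    \widetilde w(t):=\ell\int_0^t(\partial_1h)\circ\xi .
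\]
By the definition of $H$,
\begin{equation}\label{eq:two-identities}
    S_{gI}=S_I-u+w-c_0,\qquad S_I=S(a)+\ell V-\widetilde w .
\end{equation}

The second derivatives of $h$ are of class $C^{r-1}$, and $0<r-1\le2$. By
Taylor's formula, each of $w''$ and $\widetilde w''$ differs from an affine
function of $t$ by at most $C\ell^2\ell^{r-1}$. Therefore
\begin{equation}\label{eq:forcing}
    |\cL_iw|+|\cL_i\widetilde w|\le C\ell^k .
\end{equation}

The endpoints of the chord lie on the graph of $g$, so $u$, $u'$ and $v$
vanish at $0$ and $1$. Thus $Ru=u$ and $RV=V-(3t^2-2t^3)V(1)$. The latter
gives
\[
    \cL_iV=\int_0^1V-\frac{V(1)}2+i\bigl(v'(0)-6V(1)\bigr).
\]
Lemma~\ref{lem:excess} gives $u\ge cv^2$, and hence also
$u''(0)\ge2c\,v'(0)^2$. Consequently, by the Cauchy--Schwarz inequality,
\[
    \cL_iu=\int_0^1u+i\,u''(0)
    \ge c\Bigl(\int_0^1v^2+i\,v'(0)^2\Bigr)\ge c\,(\cL_iV)^2 .
\]
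The second identity in \eqref{eq:two-identities} and \eqref{eq:forcing} give
$\ell^2(\cL_iV)^2\ge\frac12D_i(I)^2-C\ell^{2k}$. Hence
\[
    \cL_iu\ge c\,D_i(I)^2/\ell^2-C\ell^{2k-2}.
\]
Now apply $\cL_i$ to the first identity in \eqref{eq:two-identities}, and use
\eqref{eq:forcing} and $2k-2\ge k$.
\end{proof}

\subsection{Explosion and the approximation bound}

The following lemma is a discrete form of the pathwise Osgood comparison for
equations with additive forcing, in which the forcing is first absorbed into
the initial value; see, for example, Li, Shiozawa and
Wang~\cite[Lemmas~3.1 and~3.2]{LSW}.

\begin{lemma}[Discrete Osgood comparison]\label{lem:osgood}
Let $\ell_m>0$ and $d_m\in\R$ satisfy
\[
    |d_m|\le C_0\ell_m^2,\quad
    d_{m+1}\le d_m-c_1d_m^2/\ell_m^2+C_0\ell_m^k,\quad m\ge0,
\]
with constants $c_1,C_0>0$. Then there is $C=C(c_1,C_0)$ such that, for every
$n\ge1$,
\[
    -d_0\le C\Bigl[\sum_{m=0}^{n-1}\ell_m^k
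    +\Bigl(\sum_{m=0}^{n-1}\ell_m^{-2}\Bigr)^{-1}\Bigr].
\]
\end{lemma}

\begin{proof}
We may assume that $A:=-d_0>2C_0\sum_{m<n}\ell_m^k$. Put
\[
    z_m:=\frac A2+c_1\sum_{j<m}\frac{d_j^2}{\ell_j^2}.
\]
Summing the hypothesis gives $-d_m\ge z_m>0$ for $m\le n$. Hence, for $m<n$,
we have $z_m\le C_0\ell_m^2$ and $z_{m+1}\ge z_m(1+c_1z_m/\ell_m^2)$. It
follows that
\[
    \frac1{z_m}-\frac1{z_{m+1}}
    \ge\frac{c_1\ell_m^{-2}}{1+c_1z_m/\ell_m^2}
    \ge\frac{c_1}{1+c_1C_0}\,\ell_m^{-2}.
\]
The left-hand sides add up to at most $1/z_0=2/A$, which proves the claim.
\end{proof}

For an arc $I$, define
\begin{equation}\label{eq:rho}
    \varrho(I):=\frac1{|I|^2}\,\max_{\sigma=\pm1}\ \inf_{n\ge1}
    \Bigl[\sum_{m=0}^{n-1}|g^{\sigma m}I|^k
    +\Bigl(\sum_{m=0}^{n-1}|g^{\sigma m}I|^{-2}\Bigr)^{-1}\Bigr].
\end{equation}
This quantity depends only on $k$ and the circle map $g$. The expression in
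brackets increases with $I$, so
\begin{equation}\label{eq:rho-monotone}
    \varrho(J)\le4\varrho(I)\quad\text{if }J\subset I\text{ and }
    |J|\ge|I|/2 .
\end{equation}

\begin{proposition}[Affine approximation]\label{prop:affine}
There is $C_*<\infty$ such that, for every arc $I$,
\[
    \|\gamma'-\Pi_I\gamma'\|_{L^\infty(I)}\le C_*\,\varrho(I).
\]
\end{proposition}

\begin{proof}
Let $J=[a,b]$ be an arc with $a\in\mathcal Z$. By \eqref{eq:apriori} and
Lemma~\ref{lem:riccati}, Lemma~\ref{lem:osgood} applies to $d_m=D_i(g^mJ)$
and $\ell_m=|g^mJ|$. This gives $-D_i(J)\le C|J|^2\varrho(J)$.

The twist map generated by $(x,X)\mapsto h(X,x)$ preserves the graph of
$-\gamma$ and induces $g^{-1}$ on it. Passing to this map changes $D_i$ into
$-D_i$ and leaves $\varrho$ unchanged. Hence
$|D_i(J)|\le C|J|^2\varrho(J)$, and \eqref{eq:difference} yields
\begin{equation}\label{eq:endpoint}
    |\gamma'(a)-(\Pi_J\gamma')(a)|\le C\varrho(J).
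\end{equation}

Now fix $I$. Let $f$ be the function $\gamma'|_I$ transferred to $[0,1]$ by an
increasing affine change of variable, and put $P_a:=\Pi_{[a,1]}f$. By
\eqref{eq:rho-monotone} and \eqref{eq:endpoint},
\[
    |f(a)-P_a(a)|\le C\varrho(I)\quad\text{for a.e. }a\in[0,1/2].
\]
The coefficients of $P_a$ are Lipschitz functions of $a\in[0,1/2]$.
Differentiating the identity $\int_a^1(f-P_a)\phi=0$, we obtain, for almost
every $a$ and all affine $\phi$,
\[
    \int_a^1(\partial_aP_a)\,\phi=-\bigl(f(a)-P_a(a)\bigr)\phi(a).
\]
Take $\phi=\partial_aP_a$. On affine functions the norms of $L^2(a,1)$ and
$L^\infty(0,1)$ are equivalent, uniformly in $a\le1/2$. Hence
$\|\partial_aP_a\|_{L^\infty(0,1)}\le C\varrho(I)$. Integrating in $a$, we get
$|f(a)-P_0(a)|\le C\varrho(I)$ for almost every $a\in[0,1/2]$.

This proves the estimate on the left half of $I$. For the right half, apply
it to the twist map generated by $h(-x,-X)$, which preserves the graph of
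$x\mapsto-\gamma(-x)$.
\end{proof}

\section{Counting Rough Arcs}\label{sec:counting}

Call an arc $J$ \emph{$\delta$-rough} if $\varrho(I)>\delta$ for every arc
$I\supset J$. In this section we show that there are few such arcs. If there
were many, some orbit would visit many of them in a short time. We then
construct a larger arc that contains one of them and has small $\varrho$. The
argument uses only that $g$ is a homeomorphism of the circle.

\begin{proposition}[Number of rough arcs]\label{prop:count}
Let $0<\ell\le1/4$ and $\ell\le\delta\le1$. If $\T$ contains $N$ pairwise
disjoint $\delta$-rough arcs of length $\ell$, then
\[
    N\le C\log^2(1/\ell)\,\delta^{-1-1/k}\,\ell^{-2/k}.
\]
\end{proposition}

\begin{proof}
Put
\[
    \eta:=\tfrac14(\delta\ell^2/2)^{1/k}<\tfrac14,\quad
    L:=1+\lfloor\log_2(1/\ell)\rfloor .
\]
It is enough to show that $N\le64L^2/(\delta\eta)$. Since $N\le1/\ell$, we may
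assume that $\eta\ge\ell$ and $N\ge1$.

\smallskip
\noindent\emph{Step $1$: a common time scale.}
For each of the given arcs $J$, set
\[
    n_\pm(J):=\sup\Bigl\{n\ge1:\sum_{m=0}^{n-1}|g^{\pm m}J|\le\eta\Bigr\},
    \quad n(J):=\min\{n_+(J),n_-(J)\}.
\]
Suppose that $n(J)\ge1/\ell$, and take $n=\lceil1/\ell\rceil$. For both signs
we then have
\[
    \sum_{m<n}|g^{\pm m}J|^k\le\eta^k\le\frac{\delta\ell^2}2,
    \qquad
    \Bigl(\sum_{m<n}|g^{\pm m}J|^{-2}\Bigr)^{-1}\le\frac{\eta^2}{n^3}
    \le\frac{\delta\ell^2}{16},
\]
where the second bound uses Jensen's inequality. This gives
$\varrho(J)<\delta$, a contradiction. Thus $1\le n(J)<1/\ell$.

Sort the arcs according to the dyadic size of $n(J)$ and a sign at which the
minimum is attained. The statement is symmetric in $g$ and $g^{-1}$. We may
therefore assume that there are a power of two $T$ and a subfamily
$\mathcal J$ of at least $N/(2L)$ arcs with $T\le n(J)=n_+(J)<2T$. For
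$J\in\mathcal J$,
\begin{equation}\label{eq:windows}
    \sum_{|m|<T}|g^mJ|\le2\eta,\qquad \sum_{m=0}^{2T-1}|g^mJ|>\eta .
\end{equation}

\smallskip
\noindent\emph{Step $2$: an orbit with many visits.}
For $x\in\T$, let $M(x)$ be the number of pairs $(J,m)$ with
$J\in\mathcal J$, $0\le m<T$ and $x\in g^mJ$. By \eqref{eq:windows},
\[
    \int_\T\bigl(M(x)+M(g^{-T}x)\bigr)\,\dd x>\frac{N\eta}{2L}.
\]
Hence there is a point $x$ with
\begin{equation}\label{eq:K-lower}
    K:=M(x)\ge\frac{N\eta}{4L}.
\end{equation}
The arcs in $\mathcal J$ are disjoint, so these $K$ pairs have distinct values
of $m$. Let $\mathcal M\subset\{0,\dots,T-1\}$ be the set of these values.

Let $I$ be the union of the $K$ corresponding arcs $g^mJ$. They all contain
$x$ and have length at most $\eta$. Thus $I$ is an arc, and it is the union
of two of them, say $g^{m'}J'$ and $g^{m''}J''$. For $0\le j<T$ we have
$|m'-j|<T$ and $|m''-j|<T$. Hence \eqref{eq:windows} gives
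\begin{equation}\label{eq:hull}
    \sum_{j=0}^{T-1}|g^{-j}I|\le4\eta .
\end{equation}
For each $m\in\mathcal M$, the arc $g^{-m}I$ contains a member of
$\mathcal J$. Therefore $|g^{-m}I|\ge\ell$ and $\varrho(g^{-m}I)>\delta$.

\smallskip
\noindent\emph{Step $3$: the middle visit.}
For at least $K/L$ of the indices $m\in\mathcal M$, the lengths $|g^{-m}I|$
lie in one common interval $[2^j\ell,2^{j+1}\ell)$. Let $m_*$ be a median of
these indices, and put $I_*:=g^{-m_*}I$.

In \eqref{eq:rho} for $I_*$, take $n=m_*+1$ when $\sigma=1$, and $n=T-m_*$
when $\sigma=-1$. In both cases all the iterates involved occur in
\eqref{eq:hull}, and at least $K/(2L)$ of them have length at most $2|I_*|$.
Hence
\[
    \delta<\varrho(I_*)\le\frac{(4\eta)^k}{|I_*|^2}+\frac{8L}K
    \le\frac\delta2+\frac{8L}K .
\]
Thus $K<16L/\delta$, and \eqref{eq:K-lower} gives $N\le64L^2/(\delta\eta)$.
\end{proof}

\section{Proofs of the Regularity Results}\label{sec:proofs}

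We use two standard facts about second differences; see
\cite[Chapter~V, \S\S4--5]{Stein}. First, for $0<s<1$ and $1\le p<\infty$, a
function $f\in L^p(\T)$ belongs to $W^{s,p}(\T)$ if and only if
\[
    \int_0^{1/8}t^{-1-sp}\|\Delta_t^2f\|_{L^p}^p\,\dd t<\infty .
\]
Second, let $f\in L^\infty(\T)$ satisfy
$\|\Delta_t^2f\|_{L^\infty}\le Ct^\alpha$ with $0<\alpha\le1$. Then $f$ has a
continuous representative, which is $\beta$-H\"older whenever
$\beta\le\alpha$ and $0<\beta<1$.

\subsection{Proof of Theorem~\ref{thm:sobolev}}

\begin{proof}
Fix $0<t\le1/8$, and put $\ell=2t$ and $J_x=[x-t,x+t]$. For almost every $x$,
the points $x$ and $x\pm t$ are Lebesgue points of $\gamma'$. Second
differences vanish on affine functions. Hence, for such $x$,
Proposition~\ref{prop:affine} and the Lipschitz bound give
\begin{equation}\label{eq:second-difference}
    |\Delta_t^2\gamma'(x)|\le C_1\min\{1,\varrho(I)\}
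    \quad\text{for every arc }I\supset J_x ,
\end{equation}
with a constant $C_1$ independent of $t$ and $x$.

Let $\ell\le\delta\le1$. If $|\Delta_t^2\gamma'(x)|>C_1\delta$ at such a
point, then $J_x$ is $\delta$-rough. Choose a maximal disjoint family of these
arcs $J_x$. Every point $x$ under consideration is within distance $\ell$ of
the centre of one of them. Put
\[
    p_0:=1+\frac1k=\frac{r+2}{r+1},\quad
    \theta:=1-\frac2k=\frac{r-1}{r+1}.
\]
Proposition~\ref{prop:count} yields
\[
    \bigl|\{x\in\T:|\Delta_t^2\gamma'(x)|>C_1\delta\}\bigr|
    \le C\log^2(1/\ell)\,\delta^{-p_0}\ell^\theta .
\]
Integrating this estimate, we obtain
\[
    \int_\T|\Delta_t^2\gamma'|^{p_0}\,\dd x
    \le C\ell^{p_0}+C\ell^\theta\log^2(1/\ell)\int_\ell^1\frac{\dd\delta}\delta
    \le C\ell^\theta\log^3(1/\ell).
\]
For $p\le p_0$ we apply H\"older's inequality, and for $p\ge p_0$ we use the
boundedness of $\gamma'$. Since $s(r,p)=\theta/\max\{p,p_0\}$, this proves
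\eqref{eq:besov}. The Sobolev regularity follows from the first fact recalled
above.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:dimension}}

\begin{proof}
Let $\omega(x)$ be the limit, as $\varepsilon\downarrow0$, of the essential
oscillation of $\gamma'$ on $[x-\varepsilon,x+\varepsilon]$. Difference
quotients of $\gamma$ are averages of $\gamma'$, so $\gamma$ is $C^1$ at $x$
whenever $\omega(x)=0$. By Proposition~\ref{prop:affine},
$\omega(x)\le2C_*\varrho(I)$ for every arc $I$ that contains $x$ in its
interior.

Fix $0<\delta\le1/4$, and put $E_\delta:=\{x:\omega(x)>2C_*\delta\}$. Every
arc centred at a point of $E_\delta$ is $\delta$-rough. For $\ell\le\delta$,
choose a maximal disjoint family of such arcs of length $\ell$.
Proposition~\ref{prop:count} shows that $E_\delta$ is covered by at most
$C_\delta\,\ell^{-2/k}\log^2(1/\ell)$ arcs of length $2\ell$. Thus $E_\delta$
has upper box dimension at most $2/k$. The singular set is contained in
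$\bigcup_{j\ge4}E_{1/j}$, so its packing dimension is at most $2/k=2/(r+1)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:bilip}}

\begin{proof}
The hypothesis gives $c|I|\le|g^mI|\le C|I|$ for all arcs $I$ and all
$m\in\Z$. Taking $n=\lceil|I|^{-(r-1)/2}\rceil$ in \eqref{eq:rho}, we obtain
\[
    \varrho(I)\le C\Bigl(n|I|^{r-1}+\frac1n\Bigr)\le C|I|^{(r-1)/2}.
\]
By \eqref{eq:second-difference},
$\|\Delta_t^2\gamma'\|_{L^\infty}\le Ct^{(r-1)/2}$. The second fact recalled
above completes the proof.
\end{proof}

\section{Construction of the Optimal Examples}\label{sec:examples}

In this section $r>1$ is arbitrary. For $V\in C^\infty(\T)$, let $\Phi_V$ be
the time-one map of the system $\dot x=y$, $\dot y=-V'(x)$. If
$\|V''\|_\infty\le1$, Sturm's comparison theorem gives
$\partial X/\partial y\ge\sin1$, so $\Phi_V$ is a twist map. For
$\varphi\in C^r(\T)$, put $T_\varphi(x,y):=(x,y+\varphi(x))$. Then
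$T_\varphi\circ\Phi_V$ is a $C^r$ twist map.

We let an invariant curve of $\Phi_V$ pass through a region where the motion
is slow. A $C^r$-small ripple is added before this region and removed after
it. Inside the region, the ripple is compressed horizontally and its slope is
amplified. Prescribing the curve and then solving for $\varphi$ is a device
of Herman~\cite{Herman1}. The sensitivity of curves that pass near a
hyperbolic orbit is also used in the destruction arguments of
Mather~\cite{Mather}.

\subsection{A local model}

\begin{lemma}[Slow passage]\label{lem:passage}
Let $U\subset\T$ be a nonempty open interval. Let $\varepsilon,M>0$, let
$m\ge2$ be an integer, and let $1\le p<\infty$ and $s(r,p)<s<1$. There exist
$V,\varphi,\gamma\in C_c^\infty(U)$ with the following properties.
\begin{enumerate}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\item Each of $\|V\|_{C^m}$, $\|\varphi\|_{C^r}$ and $\|\gamma\|_\infty$ is at
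most $\varepsilon$.
\item The map $T_\varphi\circ\Phi_V$ sends the graph of $\gamma|_U$ onto
itself. Trajectories of the flow that start on this graph stay above $U$ for
$0\le t\le1$.
\item
$\displaystyle\int_U\int_U
\frac{|\gamma'(x)-\gamma'(x')|^p}{|x-x'|^{1+sp}}\,\dd x\,\dd x'\ge M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $d=3$ if $s>(r-1)/(r+2)$. Otherwise $sp>(r-1)/(r+1)$, and we put $d=2$.

\smallskip
\noindent\emph{Step $1$: the unperturbed curve.}
After a translation, $[-5z,5z]\subset U$ for some $z>0$. Choose
$\chi\in C_c^\infty(U;[0,1])$ equal to $1$ on $[-4z,4z]$. Let $W=\lambda W_1$,
where $W_1$ is chosen as follows. If $d=2$, then $W_1(x)=x^2$. If $d=3$, then
$W_1$ is smooth, vanishes on $[-z,z]$ and is positive elsewhere. For $v>0$,
set
\[
    \gamma_*:=\chi\sqrt{W+v^2},\quad V:=-\gamma_*^2/2 .
\]
Solutions of $\dot x=\gamma_*(x)$ satisfy $\ddot x=-V'(x)$, so the graph of
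$\gamma_*$ is invariant under the flow.

Fix $\lambda\in(0,1/16]$ so small that, for all sufficiently small $v$,
\[
    \|V\|_{C^m}\le\varepsilon,\qquad
    \sqrt{W+2v^2}\le\min\{\varepsilon,z/2\}\quad
    \text{on }\operatorname{supp}\chi .
\]
From now on, constants may depend on all the data fixed so far. They do not
depend on $v$ or on the parameter $\kappa$ introduced below.

For $|x|\le4z$ and $|E|\le v^2/2$, put
\[
    y(x,E):=\sqrt{W(x)+v^2+E},\qquad
    \tau(x,E):=\int_{-3z}^x\frac{\dd\xi}{y(\xi,E)} .
\]
Thus $y(x,E)$ is the velocity of the trajectory of energy $E/2$, and
$\tau(x,E)$ is its travel time from $-3z$ to $x$. For $j\ge1$,
\begin{equation}\label{eq:tau}
    |\partial_E^j\tau|\le C_j\int_{-4z}^{4z}(W+v^2)^{-j-1/2}\,\dd\xi
    \le C_j\,v^{-d-2(j-1)} .
\end{equation}

\smallskip
\noindent\emph{Step $2$: the ripple.}
Choose $\psi\in C_c^\infty((0,1);[0,1])$ equal to $1$ on $[1/4,3/4]$. For
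$0<\kappa\le1$, define
\[
    N:=v^{-d/(r-1)},\qquad
    e(a):=\kappa v^dN^{-1}\psi(a)\sin(Na),\quad 0\le a\le1 .
\]
For small $v$ we have $|e|\le v^2/2$, and
\begin{equation}\label{eq:e}
    |e^{(j)}|\le C_j\kappa v^dN^{j-1}=C_j\kappa N^{j-r},\quad j\ge0 .
\end{equation}
By \eqref{eq:tau} and \eqref{eq:e}, for all sufficiently small $\kappa$,
uniformly in $v$,
\begin{equation}\label{eq:no-fold}
    |e'(a)\,\partial_E\tau|\le\tfrac12,\qquad
    |\tau(x,e(a))-\tau(x,0)|\le\tfrac12 .
\end{equation}

Let $n_*:=\lceil\tau(2z,0)\rceil$. For $0\le n\le n_*$ and $0\le a\le1$,
define $X_n(a)$ by
\[
    \tau(X_n(a),e(a))=n+a .
\]
This equation has a unique solution in $[-3z,4z]$. Indeed, the bound
$y\le z/2$ and \eqref{eq:no-fold} give
$\tau(4z,e(a))\ge\tau(2z,0)+7/2>n_*+1$. Differentiating, we find
\begin{equation}\label{eq:X-prime}
    X_n'(a)=y\,\bigl(1-e'(a)\,\partial_E\tau\bigr)\in[y/2,\,3y/2],
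    \quad\text{where }y=y(X_n(a),e(a)).
\end{equation}
Thus $X_n$ is a diffeomorphism of $[0,1]$ onto $I_n:=[x_n,x_{n+1}]$, where
$\tau(x_n,0)=n$. Moreover, $I_0\subset[-3z,-2z]$ and $I_{n_*}\subset[2z,3z]$.

Define $\gamma_n$ on $I_n$ by $\gamma_n(X_n(a)):=y(X_n(a),e(a))$. It agrees
with $\gamma_*$ near the endpoints of $I_n$. For $n<n_*$, the map $\Phi_V$
sends the graph of $\gamma_n$ onto that of $\gamma_{n+1}$. Let
$\gamma=\gamma_n$ on $I_n$ for $0\le n<n_*$, and let $\gamma=\gamma_*$
elsewhere. Finally, put
\[
    \varphi:=\gamma_0-\gamma_*\ \text{ on }I_0,\qquad
    \varphi:=\gamma_*-\gamma_{n_*}\ \text{ on }I_{n_*},\qquad
    \varphi:=0\ \text{ elsewhere}.
\]
Then $\Phi_V$ sends the graph of $\gamma$ onto the graph of $\gamma-\varphi$.
This proves (ii). The bounds on $V$ and $\gamma$ in (i) hold by the choice of
$\lambda$.

\smallskip
\noindent\emph{Step $3$: the $C^r$ bound.}
Let $n\in\{0,n_*\}$, so that $W\ge c$ on $I_n$. On $I_n\times[0,1]$, consider
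\[
    G(x,a):=n+a-\tau(x,e(a)).
\]
By the chain rule, \eqref{eq:tau} and \eqref{eq:e},
\[
    |\partial_a^j[\tau(x,e(a))]|
    \le C_j\sum_{i=1}^jv^{-d-2(i-1)}\Bigl(\frac{v^d}N\Bigr)^iN^j
    \le C_jN^{j-1},\quad j\ge1,
\]
because $d\ge2$. Also $\partial_xG=-1/y(x,e(a))$, and on $I_n$ all derivatives
of $y$ and $1/y$ in $(x,E)$ are bounded uniformly in $v$. Hence every partial
derivative of $G$ of order $j\ge1$ is $O(N^{j-1})$. By \eqref{eq:no-fold},
$\partial_aG\ge1/2$.

The inverse $A:=X_n^{-1}$ satisfies $G(x,A(x))=0$. Implicit differentiation
therefore gives $|A^{(j)}|\le C_jN^{j-1}$ for $j\ge1$. By \eqref{eq:e}, the
function $E:=e\circ A$ satisfies $|E^{(j)}|\le C_j\kappa N^{j-r}$ for $j\ge0$.
On $I_n$,
\[
    \varphi(x)=\pm\frac{E(x)}{y(x,E(x))+y(x,0)},
\]
so $\|\varphi^{(j)}\|_\infty\le C_j\kappa N^{j-r}$ for $j\ge0$. Interpolation
between consecutive integers gives $\|\varphi\|_{C^r}\le C\kappa$. We now fix
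$\kappa$ so small that (i) holds for all small $v$. The constants in the last
step may depend on this $\kappa$.

\smallskip
\noindent\emph{Step $4$: the Sobolev lower bound.}
Let $Z=[-z,z]$ if $d=3$, and $Z=[-4v,4v]$ if $d=2$. On $Z$ we have $W\le v^2$,
and so $v/2\le y\le2v$. Hence $Z$ contains at least $cv^{2-d}$ of the
intervals $I_n$ with $0\le n<n_*$. On each of them, differentiating
$\gamma^2=W+v^2+e(a)$ at $x=X_n(a)$ gives
\begin{equation}\label{eq:slope}
    \gamma'(x)=B(x)+\frac{e'(a)}{2\gamma(x)X_n'(a)},
    \qquad B:=\frac{W'}{2\gamma}.
\end{equation}
By \eqref{eq:X-prime}, the denominator $2\gamma X_n'$ is comparable to $v^2$.
If $d=3$, then $B=0$ on $Z$. If $d=2$, then $|W'|\le Cv$, so \eqref{eq:slope}
gives $|\gamma'|\le C$ and hence $|B'|\le C/v$ on these intervals.

Put $\ell:=v/N$. On $[1/4,3/4]$ we have $e'(a)=\kappa v^d\cos(Na)$. The map
$X_n$ sends each full period of this cosine to an interval $J$ of length
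comparable to $\ell$. This interval contains sets $J^+$ and $J^-$, each of
measure at least $c\ell$, on which $\pm(\gamma'-B)\ge cv^{d-2}$. The
oscillation of $B$ on $J$ is zero if $d=3$, and at most $C/N$ if $d=2$.
Therefore, for small $v$,
\[
    \gamma'(x)-\gamma'(x')\ge cv^{d-2},\quad x\in J^+,\ x'\in J^- .
\]
There are at least $cv^{2-d}N$ such intervals $J$ with disjoint interiors. The
integral in (iii) is thus at least
\[
    c\,v^{2-d}N\cdot v^{(d-2)p}\,\ell^{1-sp}
    =c\,v^{3-d+(d-2)p}\,\ell^{-sp}.
\]
Since $\ell=v^{(r-1+d)/(r-1)}$, this is a constant multiple of $v^\beta$,
where
\[
    \beta=p\Bigl(1-s\,\frac{r+2}{r-1}\Bigr)\ \text{ if }d=3,
    \qquad
    \beta=1-sp\,\frac{r+1}{r-1}\ \text{ if }d=2 .
\]
In both cases $\beta<0$ by the choice of $d$. Taking $v$ small enough proves
(iii).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:example}}

\begin{proof}
Let $(s_j,p_j)_{j\ge1}$ be a sequence of rational pairs with $p_j\ge1$ and
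$s(r,p_j)<s_j<1$, in which every such pair occurs infinitely often. Choose
pairwise disjoint open intervals $U_j\subset\T$. Apply
Lemma~\ref{lem:passage} on $U_j$ with the pair $(s_j,p_j)$ and with
$\varepsilon=2^{-j}$, $m=j+1$ and $M=j$. This gives functions $V_j$,
$\varphi_j$ and $\gamma_j$. Put
\[
    V:=\sum_jV_j,\quad \varphi:=\sum_j\varphi_j,\quad \gamma:=\sum_j\gamma_j .
\]
Then $V\in C^\infty(\T)$, $\|V''\|_\infty\le1$, $\varphi\in C^r(\T)$, and
$\gamma$ is continuous. Hence $F:=T_\varphi\circ\Phi_V$ is a $C^r$ twist map.

By Lemma~\ref{lem:passage}(ii), $F$ preserves the graph of $\gamma$ over each
$U_j$. Outside $\bigcup_jU_j$, the functions $V'$, $\varphi$ and $\gamma$
vanish, so the corresponding points of the graph are fixed. The graph of
$\gamma$ is therefore an essential invariant curve, and $\gamma$ is Lipschitz
by Birkhoff's theorem.

By Lemma~\ref{lem:passage}(iii), $[\gamma']_{s,p}=\infty$ for every rational
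pair in the list. Now let $p\ge1$ and $s(r,p)<s<1$ be arbitrary. Choose
rational numbers $p'\in[1,p]$ and $s'$ with $s(r,p')<s'<s$. Since
$W^{s,p}(\T)\subset W^{s',p'}(\T)$, we conclude that
$\gamma'\notin W^{s,p}(\T)$.
\end{proof}

\end{document}
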